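\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\HP}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Fill}{\mathrm{Fill}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmmain}{Theorem \ref{main}}
\numberwithin{equation}{section}

\begin{document}
\title{A Phase Transition for Large Systoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the set of closed hyperbolic surfaces of genus $g$ with systole at least $c\ln g$ undergoes a phase transition at $c=1$. For $c<1$, its Weil--Petersson probability is at least $\exp(-g^{c+o(1)})$, and $g^{2g+o(g)}$ Teichm\"uller balls of fixed radius are needed to cover it. For $c>1$, there is $\kappa>0$ such that its probability is at most $g^{-\kappa g}$ and $g^{(2-\kappa)g}$ balls suffice. The proof combines a quantitative form of Thurston's lengthening flow with the container method of Kleitman and Winston.
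\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

\noindent{\it 1.1 General introduction}

\noindent Let $\M_g$ be the moduli space of closed oriented hyperbolic surfaces of genus $g$, and let $\sys(X)$ be the length of a shortest closed geodesic of $X$. Set
$$\M_g(L)=\{X\in\M_g\mid \sys(X)\geq L\}.$$
By an area argument, this set is empty for $L>2\ln(4g-2)$.

Surfaces with systole of order $\ln g$ are unavoidable in the study of the Thurston spine \cite{T85}, the set of surfaces which are filled by their systoles. A filling set of geodesics has total length at least $2\pi(g-1)$, so few systoles can only fill if they are long \cite{APP}. The small filling sets of Irmer and Mathieu \cite{IM} and of Mathieu \cite{Ma} are found on congruence covers. This raises a basic question: are surfaces with logarithmic systole rare objects, or do they occupy a substantial part of moduli space? We show that the answer depends on the constant in front of $\ln g$, and we find where it changes.

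The size of $\M_g(L)$ will be measured in two ways. The first is the Weil--Petersson probability measure $\Prob_g$. The second is the least number $N_g(L)$ of Teichm\"uller balls of radius $r_0=\frac12\ln\frac75$ which cover $\M_g(L)$.

\begin{thmmain}
\begin{enumerate}
\item If $0<c<1$, then, as $g\to\infty$,
$$\Prob_g(\sys\geq c\ln g)\geq \exp\bigl(-g^{c+o(1)}\bigr)\quad\text{and}\quad N_g(c\ln g)=g^{2g}e^{O(g)}.$$
\item If $c>1$, there is $\kappa>0$ such that, for all large $g$,
$$\Prob_g(\sys\geq c\ln g)\leq g^{-\kappa g}\quad\text{and}\quad N_g(c\ln g)\leq g^{(2-\kappa)g}.$$
\end{enumerate}
\end{thmmain}

For fixed $L$, the number $N_g(L)$ is also $g^{2g}e^{O(g)}$, see \cite{FKM}. On this scale, nothing is lost by asking for a systole $0.99\ln g$, whereas a positive power of the count is lost at $1.01\ln g$.

The transition can also be seen from a single random surface (Corollary \ref{cor}). For $c<1$, such a surface is a $(1+o(1))$-Lipschitz image of a surface in $\M_g(c\ln g)$. For $c>1$, its Teichm\"uller distance to $\M_g(c\ln g)$ is at least a constant times $\ln g$, which is the order of the diameter of the thick part \cite{RT}.

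\bigskip\noindent{\it 1.2 Previous works}

\noindent Sublinear filling sets of systoles were discovered by Fortier Bourque \cite{FB}. For infinitely many $g$, their least cardinality $\Fill(g)$ is $o(g/\sqrt{\ln g})$ by \cite{IM}, and $O(g/\ln g)$ by \cite{Ma}. The latter matches the order of the lower bound of \cite{APP}.

Buser and Sarnak \cite{BS} found arithmetic surfaces with systole at least $\frac43\ln g-O(1)$. Thus the sets in Assertion (2) are nonempty for $c<4/3$ and infinitely many $g$. Combinatorial and probabilistic constructions were given by Petri and Walker \cite{PW}, Liu and Petri \cite{LP} and Cai \cite{Cai}. The last one reaches $\ln g-12\ln\ln g$ in every large genus. Hence the nonemptiness of the sets in Assertion (1) is known, and what is new there is their size. Assertion (2) shows that the constant $1$, at which these constructions stop, is a real barrier: a method which goes beyond it cannot produce $g^{(2-o(1))g}$ essentially different surfaces.

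For fixed $L$, Mirzakhani and Petri \cite{MP} proved that $\Prob_g(\sys\geq L)$ tends to
$$\exp\Bigl(-\int_0^L\frac{\cosh t-1}{t}\,dt\Bigr).$$
Substituting $L=c\ln g$ formally gives the lower bound of Assertion (1). We know of no earlier estimate in this range of the kind given by either assertion. For graphs, Linial and Simkin \cite{LS} constructed very many regular graphs of girth below the corresponding threshold, and graphs without short cycles have been counted in \cite{KW} and \cite{MS}.

\bigskip\noindent{\it 1.3 Main ideas of the proof and organisation of the paper}

\noindent Sections 2 and 3 deal with $c<1$. Thurston \cite{T85} observed that curves which do not fill can be lengthened simultaneously. We lengthen all short curves by flowing along the sum of their Weil--Petersson gradients. The danger is that other curves become short. By a formula of Riera \cite{R}, the rate at which a curve shrinks is bounded by its {\it intersection number} with the curves being lengthened, and this number does not change along the flow. So it is enough to check that the short curves are sparse on the initial surface. This is done in Section 2, by refining the tangle-free estimates of \cite{MT} and \cite{NWX}.

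Sections 4 and 5 deal with $c>1$. We cut a surface $X\in\M_g(c\ln g)$ along a sparse graph with $m\asymp g$ independent cycles. There are about $g^{2g-m}$ possibilities for the cut surface $Z$, and a priori $g^m$ ways to glue it back. However, balls in $Z$ grow almost as fast as in the hyperbolic plane. As a result, many pairs of gluings are incompatible, because together they would close up a short curve. When $c>1$, a counting method of Kleitman and Winston \cite{KW} turns these incompatibilities into a power saving.

The two bounds are put together in Section 6. Throughout, we set $\lambda=\ln g$. The letter $C$ denotes constants which do not depend on $g$ or on the surface, but which may depend on parameters fixed beforehand.

\section{Short Geodesics on a Random Surface}

\noindent An event holds {\it with high probability} if its probability for $\Prob_g$ tends to $1$ as $g\to\infty$.

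\bigskip\noindent{\it 2.1 Weil--Petersson volumes}

\noindent Let $V_{g,n}(x_1,\dots,x_n)$ be the volume of the moduli space of surfaces of genus $g$ with geodesic boundary components of lengths $x_i$. Set $V_{g,n}=V_{g,n}(0)$ and $V_g=V_{g,0}$. We use three published results.

\begin{enumerate}
\item[(a)] \cite{M07} The function $V_{g,n}(x)$ is a polynomial. For $F\geq0$, the expected sum of $F(\ell_{\gamma_1},\dots,\ell_{\gamma_n})$ over the mapping class group orbit of a multicurve is at most $C_nV_g^{-1}\int F(x)V(x)\,x_1\cdots x_n\,dx$. Here $V(x)$ is the product of the volume polynomials of the complementary pieces.
\item[(b)] \cite{M13} We have $V_{g,n}(x)\leq e^{(x_1+\dots+x_n)/2}\,V_{g,n}$.
\item[(c)] \cite{MZ} For fixed $n$, the volume $V_{g,n}$ is comparable to $(p-1)!\,(4\pi^2)^p/\sqrt p$, where $p=2g-2+n$.
\end{enumerate}

\noindent For fixed $q$, the sum of $\prod_i (p_i-1)!/\sqrt{p_i}$ over the positive integers with $p_1+\dots+p_q=p$ is at most $C(p-1)!/\sqrt p$. Therefore (c) gives, for fixed $k\geq0$ and $n_1,\dots,n_q$,
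\begin{equation}\label{sumvol}
\sum V_{g_1,n_1}\cdots V_{g_q,n_q}\leq C\,V_g/g^k,
\end{equation}
where the sum is over the genera with $\sum_i(2g_i-2+n_i)=2g-2-k$.

\begin{lemma}\label{moment}
\begin{enumerate}
\item The expected number of simple closed geodesics of length at most $t$ is at most $Ct^2e^t$.
\item Fix $k\geq1$ and $\theta<1$. With high probability, $X$ contains no connected subsurface of Euler characteristic $-k$ whose boundary is geodesic and has length at most $2\theta k\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from (a), (b) and (\ref{sumvol}) with $k=0$. In the second, the subsurface has boundedly many topological types, and its own volume polynomial is at most $C\lambda^C$. By (b) and (\ref{sumvol}), its complement contributes at most $Ce^{\theta k\lambda}V_g/g^k$. So the expected number of such subsurfaces is at most $C\lambda^Cg^{-(1-\theta)k}$.
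\end{proof}

\bigskip\noindent{\it 2.2 Short graphs}

\noindent In this section, a {\it graph} is a connected finite union $G\subset X$ of geodesic segments. Its {\it faces} are the components of $X\smallsetminus G$. Let $Y(G)$ be the union of a regular neighbourhood of $G$ with the faces which are discs, and set
$$e(G)=-\chi(Y(G))=-\chi(G)-\#\{\text{disc faces}\}.$$
A point has $e=-1$, and adding a pendant edge does not change $e$. Adding an edge $\sigma$ with both ends on $G$, inside a face $F$, increases $e$ by $0$ or $1$. The increase is $1$ unless a component of $F\smallsetminus\sigma$ is a disc. If $e(G)\leq0$, then $Y(G)$ is a disc or an annulus, so the image of $\pi_1(G)$ in $\pi_1(X)$ is cyclic.

\begin{lemma}\label{graphs}
Fix $k\geq1$ and $\theta<1$. With high probability, every graph of length at most $\theta k\lambda$ has $e(G)<k$.
\end{lemma}

\begin{proof}
If $e(G)\geq k$, build $G$ edge by edge and stop at a connected subgraph $G'$ with $e(G')=k$. Add to $Y(G')$ the faces which are annuli. The result has Euler characteristic $-k$, and its boundary curves are essential and pairwise non-isotopic. Their geodesic representatives have total length at most $2\,\len(G)$. This is excluded by Lemma \ref{moment}.
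\end{proof}

\begin{lemma}\label{far}
Fix $B,\eta>0$, let $g$ be large, and assume that $\sys(X)\geq1/\lambda$. Let $G$ be a graph and let $\sigma$ be a simple geodesic arc which meets $G$ exactly at its ends, with $\len(G\cup\sigma)\leq B\lambda$. If some point $y\in\sigma$ is at distance greater than $r=\eta\lambda$ from $G$, then $e(G\cup\sigma)=e(G)+1$.
\end{lemma}

\begin{proof}
Otherwise, a component $D$ of $F\smallsetminus\sigma$ is a disc, where $F$ is the face containing $\sigma$. Recall that a disc in $\HP$, or an annulus in a quotient $\HP/\langle a\rangle$ with $a$ hyperbolic, has area at most its perimeter. Let $v(r)\asymp g^\eta$ be the area of a ball of radius $r$ in $\HP$.

If $\sigma$ separates $F$, it appears once on $\partial D$. A lift of $D$ then contains a half ball of radius $r$, so $v(r)/2\leq 2B\lambda$.

If $\sigma$ does not separate $F$, then $F$ is an annulus. Its core is nonseparating in $X$, because $G$ is connected. So $F$ lifts to a cover $\HP/\langle a\rangle$, where $a$ translates by at least $1/\lambda$. The lift contains a ball of radius $r$ of this cover, so $v(r)/(4r\lambda+1)\leq 2B\lambda$.

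Both inequalities fail for large $g$.
\end{proof}

\bigskip\noindent{\it 2.3 The short geodesics are sparse}

\noindent Fix $0<c_1<1$, and let $S$ be the set of simple closed geodesics of $X$ of length at most $c_1\lambda$. For a simple closed geodesic $\alpha$, set $i(\alpha,S)=\sum_{\gamma\in S}i(\alpha,\gamma)$.

\begin{prop}\label{sparse}
There is a constant $K=K(c_1)$ such that, with high probability,
\begin{enumerate}
\item $\sys(X)\geq1/\lambda$ and $|S|\leq\lambda^3g^{c_1}$,
\item $i(\alpha,S)\leq K\ell_\alpha(X)/\sqrt\lambda$ for every simple closed geodesic $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (1) follows from Lemma \ref{moment} and Markov's inequality. Choose $\theta\in(c_1,1)$ and an integer $k$ with $(k+1)c_1<\theta k$. Set $r=\eta\lambda$, where $\eta=(\theta-c_1)/30$. We may assume Assertion (1), and the conclusion of Lemma \ref{graphs} for both $1$ and $k$. In particular,
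\begin{equation}\label{tangle}
\text{a graph of length at most $\theta\lambda$ has cyclic image in $\pi_1(X)$.}
\end{equation}

Call a geodesic of $\HP$ an {\it $S$-line} if it covers a member of $S$. We claim that a ball $B(\tilde x,\sqrt\lambda)\subset\HP$ meets a bounded number of $S$-lines. Let $x\in X$ be the image of $\tilde x$, and let $S_x$ be the set of members of $S$ which pass within $\sqrt\lambda$ of $x$.

\smallskip\noindent{\it Step 1: a short graph near all of $S_x$.} Start with $G=\{x\}$. As long as some $\gamma\in S_x$ has a point at distance greater than $2r$ from $G$, add to $G$ a shortest segment from $x$ to $\gamma$, and then $\gamma$ itself. By Lemma \ref{far}, applied to the arc of $\gamma$ through that point, each such step increases $e(G)$. After $k+1$ steps we would have $e(G)\geq k$ and
$$\len(G)\leq(k+1)(c_1\lambda+\sqrt\lambda)\leq\theta k\lambda,$$
which is impossible. So the process stops after at most $k$ steps. Taking points spaced by $r$ along $G$, we obtain a bounded set of {\it centres}, containing $x$, such that every point of every $\gamma\in S_x$ is within $3r$ of a centre.

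\smallskip\noindent{\it Step 2: coding the lines.} Consider an $S$-line which meets the ball. Let $\gamma\in S_x$ be its image, and let $a\in\pi_1(X,x)$ be a primitive translation along it. Starting from a point of the line inside the ball, divide $\gamma$ into $J=\lceil c_1/\eta\rceil$ equal arcs. Join the initial point to $x$ by the projection of a segment of the ball. Join every other division point to a centre by a segment of length at most $3r$. This writes $a$ as a product of $J$ paths between centres, each of length at most $7r$. The {\it code} of the line is the sequence of these centres. The number of codes is bounded.

Suppose that two distinct lines have the same code. Their translations differ, so two corresponding paths are not homotopic. Together they form an essential loop of length at most $14r$, which meets $\gamma$. By (\ref{tangle}), this loop is homotopic to a power of $\gamma$, so $\ell_\gamma\leq14r$. But by (\ref{tangle}) again, at most one $S$-line meeting the ball covers a geodesic of length at most $14r$. The claim follows.

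\smallskip\noindent{\it Step 3.} If $\ell_\alpha\geq\sqrt\lambda$, one period of a lift of $\alpha$ is covered by $2\ell_\alpha/\sqrt\lambda$ such balls, which gives Assertion (2). If $\ell_\alpha<\sqrt\lambda$, then $i(\alpha,S)=0$ by (\ref{tangle}).
\end{proof}

\section{The Lengthening Flow}

\noindent{\it 3.1 Gradients of length functions}

\noindent Gradients are taken for the Weil--Petersson metric on Teichm\"uller space. For simple closed curves $\alpha$ and $\gamma$, Riera's formula \cite{R} reads
$$\frac\pi2\langle\nabla\ell_\alpha,\nabla\ell_\gamma\rangle=\delta_{\alpha\gamma}\ell_\alpha+\sum\Bigl(u\ln\Bigl|\frac{u+1}{u-1}\Bigr|-2\Bigr).$$
The sum is over the pairs of distinct lifts of $\alpha$ and $\gamma$, modulo $\pi_1(X)$. For disjoint lifts, $u$ is the hyperbolic cosine of their distance, and the summand is positive. For crossing lifts, $u$ is the absolute value of the cosine of their angle, and the summand is at least $-2$. Hence
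\begin{equation}\label{riera}
\frac\pi2\langle\nabla\ell_\alpha,\nabla\ell_\gamma\rangle\geq\delta_{\alpha\gamma}\ell_\alpha-2\,i(\alpha,\gamma).
\end{equation}
We also use
\begin{equation}\label{grad}
\mathrm{div}\,\nabla\ell_\gamma\geq0\quad\text{and}\quad\|\nabla\ell_\gamma\|\leq C\ell_\gamma/\min(1,\sys).
\end{equation}
The first inequality follows from the convexity of length functions \cite{W}. For the second, the first variation of length along a harmonic Beltrami differential $\mu$ is at most $C\ell_\gamma\sup|\mu|$. The mean value inequality on an embedded disc gives $\sup|\mu|\leq C\|\mu\|_{L^2}/\min(1,\sys)$.

\bigskip\noindent{\it 3.2 Flowing to a logarithmic systole}

\begin{thm}\label{flow}
Let $0<c<c_1<1$. For large $g$, there is a set $U_g\subset\M_g$ with $\Prob_g(U_g)\to1$ and an injective map $\Phi:U_g\to\M_g(c\lambda)$, which is the time $T$ map of a smooth flow, such that
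\begin{enumerate}
\item the Jacobian of $\Phi$ is at least $\exp(-\lambda^8g^{c_1})$,
\item $\ell_\alpha(\Phi(X))\geq(1-o(1))\,\ell_\alpha(X)$, uniformly in $X\in U_g$ and in the simple closed curve $\alpha$.
\end{enumerate}
\end{thm}

\begin{proof}
Set $L=c\lambda$ and $T=4\ln\lambda$. Let $w$ be a smooth function with values in $[0,1]$ and $|w'|\leq2$, which equals $1$ on $(0,L]$ and $0$ on $[L+1,\infty)$. On Teichm\"uller space, consider the vector field
$$\xi=\frac\pi2\sum_\gamma w(\ell_\gamma)\nabla\ell_\gamma,$$
where $\gamma$ runs over all simple closed curves. The sum is locally finite, and $\xi$ is invariant under the mapping class group.

Let $U_g$ be the set of surfaces satisfying Proposition \ref{sparse}. Fix $X\in U_g$, with its set $S$ of short curves. Let $X_t$ be the trajectory of $X$, and write $\ell_\alpha(t)=\ell_\alpha(X_t)$.

Consider an interval $[0,t_0)$, with $t_0\leq T$, on which the trajectory exists and every simple curve of length at most $L+1$ belongs to $S$. On this interval, (\ref{riera}) and Proposition \ref{sparse} give, for every simple $\alpha$,
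\begin{equation}\label{ode}
\ell_\alpha'(t)\geq w(\ell_\alpha(t))\,\ell_\alpha(t)-2K\ell_\alpha(0)/\sqrt\lambda .
\end{equation}
Therefore
\begin{equation}\label{noshrink}
\ell_\alpha(t)\geq\bigl(1-2KT/\sqrt\lambda\,\bigr)\,\ell_\alpha(0)=(1-o(1))\,\ell_\alpha(0).
\end{equation}
It follows that the curves outside $S$ keep a length greater than $L+2$, and that $\sys(X_t)\geq1/(2\lambda)$. By Mumford's compactness theorem, the trajectory extends beyond $t_0$, and the same condition still holds for some time. So it holds on $[0,T]$. We set $\Phi(X)=X_T$, and (\ref{noshrink}) is Assertion (2).

Whenever $\ell_\alpha(t)\leq L$, the inequalities (\ref{ode}) and (\ref{noshrink}) give $\ell'_\alpha(t)\geq\ell_\alpha(t)/2$. Since $\ell_\alpha(0)\geq1/\lambda$, we obtain
$$\ell_\alpha(T)\geq\min\bigl(L,\,e^{T/2}/\lambda\bigr)=L.$$
A shortest closed geodesic is simple, so $\Phi(X)\in\M_g(L)$.

Finally, by (\ref{grad}), along the trajectory we have
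$$\mathrm{div}\,\xi\geq-\pi\sum_{\ell_\gamma\leq L+1}\|\nabla\ell_\gamma\|^2\geq-C|S|\lambda^4.$$
Integrating over $[0,T]$ gives Assertion (1). The map $\Phi$ is injective on moduli space because the flow is equivariant.
\end{proof}

\section{Cutting a Surface with Large Systole}

\noindent In Sections 4 and 5, we fix $0<\varepsilon\leq1/2$ and set
$$L=(1+\varepsilon)\lambda,\qquad\eta=\varepsilon/200,\qquad r=(1+\varepsilon/2)\lambda/4,\qquad r_1=r/(1+\eta).$$
The genus is assumed to be large in terms of $\varepsilon$.

\bigskip\noindent{\it 4.1 Grids and cut systems}

\noindent On each surface $X$ with $\sys(X)\geq10$, choose a Delaunay triangulation of a maximal $1$-separated set, and call it the {\it grid} of $X$. Its triangles have sides in $[1,2]$ and circumradius at most $1$. So they belong to a fixed compact family of nondegenerate triangles. In particular, the grid has at most $Cg$ cells, and a ball of radius $t$ meets at most $Ce^t$ of them.

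By compactness, there is $\tau=\tau(\eta)>0$ with the following property. Suppose that two surfaces, possibly with boundary, are triangulated in the same way by such triangles, and that corresponding edge lengths differ by at most $\tau$. Then they are related by a $(1+\eta)$-bi-Lipschitz homeomorphism which respects the triangulations and the midpoints of edges. The {\it type} of such a surface is its oriented triangulation, up to isomorphism, together with its edge lengths rounded down to multiples of $\tau$.

A {\it cut system of size $m$} is a subgraph $W$ of the grid, not necessarily connected and without isolated vertices, together with a maximal forest of $W$, such that $X\smallsetminus W$ is connected and exactly $m$ edges of $W$ are outside the forest. These $m$ edges are called {\it special}. Cutting $X$ along $W$ gives a connected triangulated surface $Z$ with boundary. Each special edge gives two boundary edges of $Z$, called its {\it sides}.

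For a boundary edge $a$ of $Z$, let $N(a,t)$ be the set of triangles which can be reached from the midpoint of $a$ by a path in $Z$ of length at most $t$. Our goal is a cut system of size proportional to $g$ for which these sets are almost as large as balls in $\HP$.

\bigskip\noindent{\it 4.2 A sparse graph}

\begin{lemma}\label{random}
Let $R$ be a large constant, and set $w=R/100$ and $m=\lceil e^{-R/2}\Area(X)\rceil$. For large $g$, every $X\in\M_g(L)$ contains a simple graph $G$ with at most $m$ vertices and exactly $12m$ edges, whose edges are geodesic segments of length in $[R-1,R]$, such that
\begin{enumerate}
\item two edges without a common vertex are at distance at least $4w$,
\item two edges with a common vertex make an angle at least $e^{-R/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=\Area(X)$, and let $v\asymp e^R$ be the area of an annulus with radii $R-1$ and $R$. Choose $m$ independent uniform points. Join each pair at distance in $[R-1,R]$ by its shortest segment, independently with probability $q=100e^{R/2}/v$. The expected number of edges is $\binom m2qv/A\geq40m$.

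The set of pairs of points at distance in $[R-1,R]$ has measure $Av$. By invariance of the Liouville measure, the point at a given fraction of the corresponding segment is uniformly distributed. Hence the pairs whose segment meets a given unit ball have measure at most $CRv$. The $4w$-neighbourhood of an edge is covered by $CRe^{4w}$ unit balls. So the expected number of pairs of edges violating (1) is at most
$$m^4\cdot\frac{qv}{A}\cdot\frac{CR^2e^{4w}qv}{A^2}\leq CR^2e^{4w-R/2}\,m.$$
The expected number of pairs violating (2) is at most $m^3(qv/A)^2e^{-R/10}\leq Ce^{-R/10}m$. Here $C$ is universal, so both numbers are less than $m$ for large $R$. Delete one edge from each violating pair. For some outcome, at least $12m$ edges remain.
\end{proof}

By (2) and the sine rule, the points of an edge at distance at least $R/4$ from one of its vertices are at distance greater than $4w$ from the other edges at that vertex.

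\bigskip\noindent{\it 4.3 Growth in the complement of a graph}

\begin{lemma}\label{growth}
There is a constant $C(\eta)$ with the following property. Let $X\in\M_g(L)$, let $W$ be a subgraph of its grid, and let $C(\eta)\leq t\leq L/4$. From each point outside a set of area $C(\eta)\,\len(W)$, at least $e^{(1-3\eta)t}/C(\eta)$ triangles can be reached by paths of length at most $t$ avoiding $W$.
\end{lemma}

\begin{proof}
Let $\rho$ be a large constant. The {\it free walk} on $\HP$ moves at each step by a distance $\rho$ in a uniformly chosen direction. The increments of a Busemann function along this walk are independent, and distributed as $\beta=\ln(\cosh\rho+\sinh\rho\cos\phi)$ with $\phi$ uniform. The mean of $e^{-\beta/2}$ is at most $C\rho e^{-\rho/2}$. By Markov's inequality, after $n$ steps the walk is within $(1-\eta)n\rho$ of its origin with probability at most $(C\rho e^{-\eta\rho/2})^n$. Fix $\rho$ such that $C\rho e^{-\eta\rho/2}\leq1/64$ and $e^{\eta\rho}\geq2$.

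The law of the walk is rotation invariant, and a triangle of the lifted grid at distance $s$ subtends an angle at most $Ce^{-s}$. So, after $n$ steps, the probability of lying in a given set $\mathcal T$ of triangles is at most
\begin{equation}\label{free}
64^{-n}+C|\mathcal T|\,e^{-(1-\eta)n\rho}.
\end{equation}

Now run the walk on $X$ for $j=\lfloor t/\rho\rfloor$ steps, but cancel each step whose segment meets $W$. This chain is reversible for the area measure. From a uniform starting point, each step is cancelled with probability at most $C\rho\,\len(W)/\Area(X)$, by Crofton's formula. By Markov's inequality, the following holds for all starting points $x$ outside a set of area $C\rho\,\len(W)/\eta$: with probability at least $1/2$, fewer than $\eta j$ steps are cancelled.

Fix such an $x$, and let $\mathcal T$ be the set of triangles it can reach. As $t+2<L/2$, we may view $\mathcal T$ in $\HP$. There are at most $2^j$ possibilities for the set of cancelled steps. For each of them, the other $n\geq(1-\eta)j$ directions drive a free walk, which must end in $\mathcal T$. By (\ref{free}),
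$$\tfrac12\leq2^j\Bigl(8^{-j}+C|\mathcal T|\,e^{-(1-\eta)^2j\rho}\Bigr).$$
Since $2^j\leq e^{\eta j\rho}$, we get $|\mathcal T|\geq e^{(1-3\eta)j\rho}/C$.
\end{proof}

\bigskip\noindent{\it 4.4 Existence of good cut systems}

\begin{prop}\label{cut}
There is $\delta=\delta(\varepsilon)>0$ such that, for large $g$, every $X\in\M_g(L)$ has a cut system of size $m=\lceil\delta\,\Area(X)\rceil$ for which
$$|N(a,r_1)|\geq e^{(1-4\eta)r_1}$$
whenever $a$ is a side of a special edge.
\end{prop}

\begin{proof}
Let $G$ be the graph of Lemma \ref{random}. The constant $R$ will be chosen in Step 2, and then $\delta=e^{-R/2}$. The constants $C_0$, $C_1$ below are universal.

\smallskip\noindent{\it Step 1: moving $G$ into the grid.} For each vertex $p$ of $G$, choose a nearest grid vertex. For each edge $e=pq$, let $P_e$ be a shortest edge path between the grid vertices chosen for $p$ and $q$. It is a simple path and a uniform quasi-geodesic, so it stays within a distance $C_0$ of $e$. Choose an edge $e'$ of $P_e$ within $C_0$ of the midpoint of $e$, and call it a {\it middle edge}. It divides $P_e$ into two half paths.

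Let $B_p$ be the union of the half paths issued from $p$. By the separation properties of $G$, the connected graphs $B_p$ are pairwise disjoint. Let $W_1$ be the union of the middle edges and of a spanning tree of each $B_p$. Then $\len(W_1)\leq C_1Rm$, and contracting the trees turns $W_1$ into $G$.

\smallskip\noindent{\it Step 2: the sides of the middle edges.} For each edge $e$, consider the ball of radius $w$ around its midpoint, and remove the $C_0$-neighbourhood of $e$. This leaves two regions, each of area at least $e^w/C_1$. The $24m$ regions are pairwise disjoint.

Apply Lemma \ref{growth} to $W_1$, with $t=r_1-C_1R$. The exceptional set has area at most $C(\eta)C_1Rm$. Choose $R$ so large that $C(\eta)C_1^2R<e^w$. Then at most $m$ regions are contained in the exceptional set. Call $e'$ {\it good} if neither region of $e$ is among them.

Within $2w$ of the midpoint of $e$, the graph $W_1$ coincides with $P_e$, and the two regions lie on opposite sides of $P_e$. Starting from a point of one region, move towards the midpoint until $P_e$ is met or the midpoint is reached, and then follow $P_e$, on the same side, to $e'$. If $P_e$ has not yet been met, continue first along the same geodesic, which crosses $P_e$ within the ball. This joins each region to the corresponding side of $e'$, without crossing $W_1$, by a path of length at most $C_1R$. So, for large $g$, both sides of a good middle edge satisfy the required inequality. It remains true when edges are deleted from $W_1$.

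\smallskip\noindent{\it Step 3: connecting the complement.} Suppose that $X\smallsetminus W_1$ has $F\geq2$ components. The boundary modulo $2$ of each component is a nonzero cycle of $W_1$. Since $G$ is simple, this cycle contains at least three middle edges. Hence $3F\leq24m$. As long as the complement is disconnected, some middle edge separates two different components, and we delete it. At the end, at least $4m$ middle edges remain.

Extend the trees of Step 1 to a maximal forest of the remaining graph. This uses fewer than $m$ middle edges. At least $3m$ middle edges are left outside the forest, and at least $2m$ of them are good. Keep $m$ good ones as special edges. Delete the other edges outside the forest, and the isolated vertices.
\end{proof}

\section{Counting the Gluings}

\noindent{\it 5.1 The number of types}

\noindent The following bound is standard, compare \cite{FKM}.

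\begin{lemma}\label{maps}
The number of connected oriented triangulated surfaces of genus $h$, possibly with boundary, with at most $E$ edges is at most $C^EE^{2h}$.
\end{lemma}

\begin{proof}
Cap each boundary component by a marked polygon. Choose a spanning tree, and $2h$ further edges such that the complement of the resulting graph is a disc. Cut these $2h$ edges in their middles. The surface is determined by the resulting plane tree with $4h$ marked leaves, a pairing of these leaves, a system of noncrossing chords in the disc, and the marked faces. There are at most $(4h)^{2h}$ pairings, and at most $C^E$ choices for the other data.
\end{proof}

Let $Z$ come from a cut system $W$ of size $m$ with $n$ components. Then $\chi(Z)=2-2g+m-n$, and $Z$ has at least $n$ boundary components. So its genus $h$ satisfies $2h\leq2g-m$. Including the rounded lengths, we find that
\begin{equation}\label{types}
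\text{the cut surfaces $Z$ have at most $C^gg^{2g-m}$ types.}
\end{equation}

\bigskip\noindent{\it 5.2 Conflicts}

\noindent For each of these types, fix one representative $Z_0$, obtained by cutting some $X_0\in\M_g(L)$. In $Z_0$, write $N(a)=N(a,r)$. A boundary edge $a$ is {\it rich} if $|N(a)|\geq e^{(1-5\eta)r}$. Two distinct ordered pairs $(a,a')$ and $(b,b')$ of rich edges are {\it in conflict} if
$$N(a)\cap N(b)\neq\emptyset\quad\text{and}\quad N(a')\cap N(b')\neq\emptyset.$$

\begin{lemma}\label{conflict}
Let $X\in\M_g(L)$ carry a cut system as in Proposition \ref{cut}, and identify the cut surface $Z$ with the representative $Z_0$ of its type. Order the two sides of each special edge. This gives $m$ pairs of rich edges, no two of which are in conflict.
\end{lemma}

\begin{proof}
The identification is $(1+\eta)$-bi-Lipschitz, and $(1-4\eta)r_1\geq(1-5\eta)r$. So the sides are rich.

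Suppose that the pairs $(a,a')$ and $(b,b')$, coming from special edges $e_1\neq e_2$, are in conflict. Then $Z$ contains a path from $a$ to $b$ and a path from $a'$ to $b'$, each of length at most $(1+\eta)(2r+2)$. In $X$, they form a closed curve of length less than $L$. After a small perturbation, this curve crosses $e_1$ once, $e_2$ once, and no other edge of $W$. Hence it crosses exactly once the cycle formed by $e_1$ and a path of the forest. So it is essential, which contradicts $\sys(X)\geq L$.
\end{proof}

The next lemma is where the hypothesis $c>1$ enters. Set $\sigma=\varepsilon/20$.

\begin{lemma}\label{saturation}
Every set $\mathcal A$ of at least $g^{2-\sigma}$ ordered pairs of rich edges contains a pair which is in conflict with at least $g^{1+\varepsilon/4}$ members of $\mathcal A$.
\end{lemma}

\begin{proof}
Set $n(a,b)=|N(a)\cap N(b)|$, and let $d(a,b)$ be the distance in $X_0$ between the midpoints of $a$ and $b$. A triangle counted by $n(a,b)$ lies in the balls of radius $r+2$ around both midpoints. Since $4r+8<L$, these balls meet as they do in $\HP$, so their intersection lies in a ball of radius $r-d(a,b)/2+C$. Hence $n(a,b)\leq Ce^{r-d(a,b)/2}$, and $n(a,b)=0$ if $d(a,b)>2r+4$. At most $Ce^t$ boundary edges are within $t$ of $a$. Therefore
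\begin{equation}\label{square}
\sum_b n(a,b)^2\leq Cre^{2r}.
\end{equation}

For two triangles $z,z'$, let $F(z,z')$ be the number of $(a,a')\in\mathcal A$ with $z\in N(a)$ and $z'\in N(a')$. There are at most $Cg^2$ pairs of triangles, and $\sum F\geq|\mathcal A|\,e^{2(1-5\eta)r}$. By the Cauchy--Schwarz inequality,
$$\sum_{(a,a')\in\mathcal A}\ \sum_{(b,b')\in\mathcal A}n(a,b)\,n(a',b')=\sum F^2\geq\frac{|\mathcal A|^2e^{4(1-5\eta)r}}{Cg^2}.$$
So, for some $(a,a')\in\mathcal A$, the inner sum is at least $g^{-\sigma}e^{4(1-5\eta)r}/C$. By (\ref{square}), the squares of its terms add up to at most $Cr^2e^{4r}$. By the Cauchy--Schwarz inequality again, its number of nonzero terms is at least
$$\frac{g^{-2\sigma}e^{4r-40\eta r}}{Cr^2}\geq\frac{g^{1+3\varepsilon/10}}{Cr^2},$$
because $e^{4r}=g^{1+\varepsilon/2}$ and $e^{40\eta r}\leq g^{\varepsilon/10}$. Each nonzero term with $(b,b')\neq(a,a')$ is a conflict.
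\end{proof}

\bigskip\noindent{\it 5.3 The power saving}

\begin{thm}\label{count}
For large $g$, the grids of the surfaces in $\M_g((1+\varepsilon)\ln g)$ have at most $C^gg^{2g-\sigma m}$ types, where $m=\lceil4\pi\delta(g-1)\rceil$.
\end{thm}

\begin{proof}
Fix $Z_0$. We first count the sets $I$ of $m$ pairs of rich edges without conflicts, by the algorithm of Kleitman and Winston \cite{KW}.

Order the pairs once and for all. Start with the set $\mathcal A$ of all pairs of rich edges, so that $|\mathcal A|\leq Cg^2$. While $|\mathcal A|\geq g^{2-\sigma}$, take the first member $u$ of $\mathcal A$ having the largest number of conflicts within $\mathcal A$, and remove it. If $u\in I$, record $u$, and also remove from $\mathcal A$ all the pairs in conflict with $u$.

By Lemma \ref{saturation}, at most $Cg^{1-\varepsilon/4}$ pairs are recorded. So there are $e^{o(g)}$ possibilities for the set of recorded pairs. This set determines the whole run of the algorithm, hence the final set $\mathcal A$. The members of $I$ which were not recorded lie in this final set, which has fewer than $g^{2-\sigma}$ elements. So the number of sets $I$ is at most
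$$e^{o(g)}\bigl(e\,g^{2-\sigma}/m\bigr)^m\leq C^gg^{(1-\sigma)m}.$$

Now let $X\in\M_g(L)$, with a cut system given by Proposition \ref{cut}. By Lemma \ref{conflict}, the pairs of sides of its special edges form such a set $I$. Gluing these sides turns $Z$ into the surface $X$ cut along a forest. Each of its boundary components runs around a tree, so the remaining gluing is a noncrossing matching of boundary edges. There are at most $C^g$ such matchings. The type of the grid of $X$ is determined by the type of $Z$, the set $I$ and this matching. By (\ref{types}), the number of possibilities is at most $C^gg^{2g-m}g^{(1-\sigma)m}$.
\end{proof}

\section{The Threshold}

\noindent{\it 6.1 Teichm\"uller balls}

\begin{lemma}\label{balls}
There is a universal constant $C$ such that
\begin{enumerate}
\item a Teichm\"uller ball of radius $r_0$ has Weil--Petersson volume at most $C^g$,
\item a Teichm\"uller ball of radius $t$ is covered by $C^{g(1+t)}$ balls of radius $r_0$.
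\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the centre. Let $\mathcal B$ be the convex set of harmonic Beltrami differentials on $X$ with $\|\mu\|_\infty\leq1/2$, and let $\Psi(\mu)$ be the point of Teichm\"uller space defined by $\mu$. We use the following classical facts, see \cite{Ga}. By Nehari's bound and the Schwarz lemma, the Bers embedding based at $X$ sends the class of any Beltrami differential $\nu$ to a quadratic differential of norm at most $\frac32\|\nu\|_\infty$. By the Ahlfors--Weill theorem, a quadratic differential of norm $s<1/2$ is the image of a harmonic Beltrami differential of norm $2s$. Taking $\|\nu\|_\infty\leq1/6$, we see that $\Psi(\mathcal B)$ contains the ball of radius $r_0$.

At $\mu\in\mathcal B$, the vector $d\Psi_\mu(\nu)$ has Teichm\"uller norm at most $\frac43\|\nu\|_\infty$. The Weil--Petersson norm is at most $C\sqrt g$ times the Teichm\"uller norm. So $d\Psi_\mu(\mathcal B)$ lies in a Euclidean ball of radius $C\sqrt g$ in dimension $6g-6$, whose volume is at most $C^g$. The volume of $\Psi(\mathcal B)$ is at most the average over $\mu$ of the volume of $d\Psi_\mu(\mathcal B)$. This proves (1).

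The set $\mathcal B$ is a ball in a normed space of dimension $6g-6$, and $\Psi$ is $\frac43$-Lipschitz on it. So a ball of radius $r_0$ is covered by $C^g$ balls of radius $r_0/2$. Since the Teichm\"uller metric is geodesic, (2) follows by induction on $\lceil2t/r_0\rceil$.
\end{proof}

\bigskip\noindent{\it 6.2 The main theorem}

\begin{thm}\label{main}
\begin{enumerate}
\item If $0<c<1$, then, as $g\to\infty$,
$$\Prob_g(\sys\geq c\ln g)\geq \exp\bigl(-g^{c+o(1)}\bigr)\quad\text{and}\quad N_g(c\ln g)=g^{2g}e^{O(g)}.$$
\item If $c>1$, there is $\kappa>0$ such that, for all large $g$,
$$\Prob_g(\sys\geq c\ln g)\leq g^{-\kappa g}\quad\text{and}\quad N_g(c\ln g)\leq g^{(2-\kappa)g}.$$
\end{enumerate}
\end{thm}

\begin{proof}
By (c) of Subsection 2.1, we have $V_g=g^{2g}e^{O(g)}$. So Lemma \ref{balls} gives, for every $L$,
\begin{equation}\label{compare}
\Prob_g(\sys\geq L)\leq C^gg^{-2g}N_g(L).
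\end{equation}
Moreover, two surfaces whose grids have the same type are $(1+\eta)^2$-quasiconformally equivalent, so they are within $r_0$ of each other. Hence $N_g(L)$ is at most the number of types occurring in $\M_g(L)$, provided that $L\geq10$.

Let $c<1$. For every $c_1\in(c,1)$, Theorem \ref{flow} gives
$$\Prob_g(\sys\geq c\ln g)\geq(1-o(1))\exp(-\lambda^8g^{c_1}).$$
This is the first inequality of Assertion (1). With (\ref{compare}), it gives the lower bound on $N_g(c\ln g)$. The upper bound follows from Lemma \ref{maps}.

Let $c>1$, and set $\varepsilon=\min(c-1,1/2)$. By Theorem \ref{count}, we have $N_g(c\ln g)\leq C^gg^{2g-\sigma m}$, where $m\geq4\pi\delta(g-1)$. With (\ref{compare}), this proves Assertion (2) for $\kappa=\sigma\delta$.
\end{proof}

\bigskip\noindent{\it 6.3 Consequences}

\begin{cor}\label{cor}
\begin{enumerate}
\item Let $c<1$. With high probability, $X$ is the image of a surface of $\M_g(c\ln g)$ under a $(1+o(1))$-Lipschitz homeomorphism.
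\item Let $c>1$. There is $\kappa'>0$ such that, for large $g$ and with probability at least $1-g^{-\kappa'g}$, the Teichm\"uller distance from $X$ to $\M_g(c\ln g)$ is at least $\kappa'\ln g$.
\item Let $b<2\pi$. There is $\kappa>0$ such that, for large $g$, the surfaces which are filled by at most $bg/\ln g$ of their systoles are covered by $g^{(2-\kappa)g}$ balls of radius $r_0$.
\end{enumerate}
\end{cor}

\begin{proof}
By a theorem of Thurston \cite{T86}, the least Lipschitz constant of a homeomorphism in a given homotopy class is the supremum of the length ratios of simple closed curves. So (1) follows from Assertion (2) of Theorem \ref{flow}.

By Theorem \ref{main} and Lemma \ref{balls}, the $t$-neighbourhood of $\M_g(c\ln g)$ has probability at most $C^{g(1+t)}g^{-\kappa g}$. Taking $t=\kappa'\ln g$ with $\kappa'$ small gives (2).

The complementary discs of a filling set have area at most their perimeter, so the set has total length at least $2\pi(g-1)$. The surfaces in (3) therefore have systole at least $(2\pi/b-o(1))\ln g$, and Theorem \ref{main} applies.
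\end{proof}

\bigskip\noindent{\it 6.4 Final remark}

\noindent The lower bound of \cite{APP} for $\Fill(g)$ is asymptotic to $\pi g/\ln g$. Corollary \ref{cor} shows that any surface which comes closer to it than a factor $2$ lies on the rare side of the threshold.

Theorem \ref{main} says nothing at $c=1$, and it does not determine the largest possible systole. We also have not proved that the lower bound $\exp(-g^{c+o(1)})$ is sharp for $c<1$, although the formula of \cite{MP} suggests that it is. It would be interesting to know whether $\ln N_g(c\ln g)/(g\ln g)$ jumps as $c$ crosses $1$.

\end{document}
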